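\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\RR}{\mathcal R}
\newcommand{\VV}{\mathcal V}
\newcommand{\YY}{\mathcal Y}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cone}{\operatorname{cone}}

\title{Higher Kazhdan property of matrix groups over commutative rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a finitely generated commutative ring and $n\geq 3$. We prove that $H^i(E_n(R),\HH)=0$ for $i=0,1,\dots,n-2$ and every unitary representation $\HH$ without nonzero invariant vectors. In other words, the elementary group $E_n(R)$ has the higher Kazhdan property $(T_{n-2})$. In particular, this holds for the universal lattices $\SL_n(\Z[x_1,\dots,x_k])$, for any number of variables. The range depends neither on the dimension nor on the residue fields of $R$, and it cannot be improved in general. The proofs are based on Volodin spaces and on hemisphere complexes over rings.
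\end{abstract}

\maketitle

\section{Introduction}

Two vanishing theorems are known for the elementary matrix groups over an infinite finitely generated commutative ring. The first cohomology vanishes for all unitary representations, and the $L^2$-Betti numbers vanish in all degrees below the rank. In this article we prove their common generalization: the cohomology vanishes in all degrees below the rank for all unitary representations without invariant vectors. We begin with the definitions.

Let $G$ be a countable group. Following Bader and Sauer \cite{bs}, $G$ has \emph{property $(T_d)$} if
\[
H^i(G,\HH)=0\qquad(0\le i\le d)
\]
for every unitary representation $\HH$ with $\HH^G=0$. The cohomology is the ordinary, unreduced one. Property $(T_1)$ is Kazhdan's property (T). For a commutative ring $R$, let $e_{ij}(a)$ be the matrix that differs from the identity only by the entry $a$ in position $(i,j)$, $i\ne j$. These matrices generate the subgroup $E_n(R)$ of $\GL_n(R)$. Our main result is the following.

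\begin{theorem}\label{main}
Let $R$ be a finitely generated commutative ring and $n\ge3$. Then $E_n(R)$ has property $(T_{n-2})$.
\end{theorem}

The range is optimal for every $n$, because $b^{(2)}_{n-1}(\SL_n(\mathbb F_q[x]))\neq0$ (cf. \cite{pst}). Invariant vectors must be excluded, because $H_2(E_n(R),\Z)=K_2(R)$ for large $n$, and this group need not be torsion.

\begin{corollary}\label{cor1}
Let $n\ge3$ and $k\ge0$, and let $G$ be $\SL_n(\Z[x_1,\dots,x_k])$ or $\SL_n(\mathbb F_q[x_1,\dots,x_k])$. Every subgroup $\Gamma$ of finite index in $G$ has property $(T_{n-2})$, and the restriction $H^i(G,\mathbb C)\to H^i(\Gamma,\mathbb C)$ is an isomorphism for $i\le n-2$.
\end{corollary}

\begin{corollary}\label{cor2}
Let $R$ and $n$ be as in Theorem \ref{main}, and let $E_n(R)\le G\le\GL_n(R)$. For every unitary representation $\HH$ of $G$ and every $i\le n-2$,
\[
H^i(G,\HH)\cong H^i(G,\HH^{E_n(R)}).
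\]
In particular, if $R$ is infinite, the unreduced cohomology $H^i(G,l^2(G))$ is zero for $i\le n-2$.
\end{corollary}

The vanishing of $b_i^{(2)}(\SL_n(R))$ for $i\le n-2$ was proved by Bader--Furman--Sauer \cite{bfs} for infinite integral domains and by Ji--Ye \cite{jy} for all infinite commutative rings. Their arguments use von Neumann dimension and do not apply to general unitary coefficients. Property (T) for $E_n(R)$ is due to Shalom and Vaserstein (cf. \cite{sh}), and to Ershov--Jaikin-Zapirain \cite{ej} for noncommutative rings. We use it in the proof.

The higher Kazhdan property goes back to Garland \cite{ga} and Dymara--Januszkiewicz \cite{dj}, who treated groups acting on buildings. Bader and Sauer \cite{bs} proved $(T_{r-1})$ for lattices in simple Lie groups of rank $r$, which gives Theorem \ref{main} for $R=\Z$. Their result is extended to $L^p$-coefficients in \cite{bbbs}. Marchionna \cite{ma} treats twin building lattices of large thickness and their unipotent subgroups. See \cite{bs2} for a survey. All these results use an ambient Lie group or a locally finite building, and neither is available for $\SL_n(\Z[x])$.

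We work instead with the Volodin space $X_n(R)$, the union of the classifying spaces of the unitriangular subgroups. The proof has three parts.

\begin{enumerate}
\item[(i)] Over $\Z[x_1,\dots,x_k]$, a chain of dimension at most $n-2$ can be deformed at bounded cost into a chain whose matrix entries have half the size (Sections \ref{hemi} and \ref{short}). This takes the place of the polynomial filling theorem of Leuzinger--Young \cite{ly} in the strategy of \cite{bs}. The argument is inspired by Schulz's hemisphere complexes \cite{sc}, their use by Bux--K\"ohl--Witzel \cite{bkw}, and the pushing method of Bieri--Renz \cite{br}.
\item[(ii)] After averaging and taking an ultraproduct, a cocycle becomes a cocycle in a finite complex of spaces of invariant vectors. This complex is exact below the rank (Section \ref{inv}). Here we build on the idea, from \cite{dj} and \cite{ej}, of comparing the invariant vectors of different root subgroups.
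\item[(iii)] The group $E_n(R)$ acts trivially on the low-dimensional homology of the corresponding cover of $X_n(R)$ (Section \ref{cent}). This is a higher form of the centrality of $K_2$. The proof follows the localization and root elimination methods developed for $K_2$ by van der Kallen \cite{vdk}, Tulenbaev \cite{tu} and Voronetsky \cite{vo}.
\end{enumerate}

\section{Volodin spaces}

Rings are commutative. A chain complex or a pair is \emph{acyclic below $d$} if its homology vanishes in degrees $<d$. For a space we use reduced homology, so the empty space has homology in degree $-1$.

Put $r=n-1$, $[n]=\{1,\dots,n\}$ and $\mathfrak a=\mathbb R^n/\mathbb R(1,\dots,1)$. We identify a pair $\alpha=ij$, $i\neq j$, with the root $\theta\mapsto\theta_i-\theta_j$. A \emph{pattern} is a set $\sigma$ of roots which is a strict partial order on $[n]$. Let $\rk\sigma$ be the dimension of its span, and put
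\[
C_\sigma=\{\theta\in\mathfrak a\mid\alpha(\theta)>0\text{ for all }\alpha\in\sigma\},\qquad
U_\sigma(R)=\langle e_\alpha(R)\mid\alpha\in\sigma\rangle .
\]
The hyperplanes $\theta_i=\theta_j$ cut $\mathfrak a$ into relatively open cones, called \emph{faces}. For a face $F$, let $\sigma_F$ be the set of roots that are positive on $F$, and put $U_F=U_{\sigma_F}$.

For a group $\Gamma$, let $E\Gamma$ be the simplicial set of all tuples $(g_0,\dots,g_p)$ in $\Gamma$. The elements $g_i^{-1}g_j$ are the \emph{quotients} of the tuple.

\begin{definition}
The Volodin space $V_n(R)\subset E\GL_n(R)$ consists of the tuples whose quotients lie in a common $U_\sigma(R)$. The least such $\sigma$ is the \emph{support} of the tuple. We put $X_n(R)=\GL_n(R)\backslash V_n(R)=\bigcup_\sigma BU_\sigma(R)$.
\end{definition}

The component $V_n^0(R)$ of the identity has vertex set $E_n(R)$. Enlarging the ambient group only replaces such a complex by a disjoint union of copies of it, and we do this without comment. For $n\ge3$, the fundamental group of $X_n(R)$ is the Steinberg group $\St_n(R)$ (cf. \cite{su2}).

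\begin{lemma}\label{supp}
Let $N\le U_\sigma(R)$ be a subgroup defined by conditions $g_\alpha\in A_\alpha$ $(\alpha\in\sigma)$, where the $A_\alpha$ are additive subgroups of $R$. Let $\partial BN$ consist of the simplices whose support is smaller than $\sigma$. Then $(BN,\partial BN)$ and its pullback along any fibration are acyclic below $\rk\sigma$, with any local coefficients.
\end{lemma}

\begin{proof}
Let $\alpha_1,\dots,\alpha_d$ be the covering relations of $\sigma$, so that $d\ge\rk\sigma$. The surjection $N\to\prod A_{\alpha_i}$ gives a fibration $BN\to\prod BA_{\alpha_i}$, and $\partial BN$ is the preimage of the fat wedge. The product is obtained from the fat wedge by attaching cells of dimension at least $d$. Apply the Serre spectral sequence.
\end{proof}

\begin{lemma}\label{fan}
Let $Y$ be a subcomplex of $V_n(R)$, and let $Y_F$ consist of its simplices with support in $\sigma_F$. Let $\Omega\subset\mathfrak a$ be an open convex union of faces that meets $C_\sigma$ for every support $\sigma$ occurring in $Y$. Summing over the faces $F\subset\Omega$, we have an exact sequence
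\[
0\to\bigoplus_{\dim F=0}C_*(Y_F)\to\dots\to\bigoplus_{\dim F=r}C_*(Y_F)\to C_*(Y)\to0 .
\]
\end{lemma}

\begin{proof}
A simplex with support $\sigma$ contributes the compactly supported cellular cochain complex of $\Omega\cap C_\sigma\cong\mathbb R^r$.
\end{proof}

\begin{lemma}\label{convex}
Let $Q\subset\mathfrak a$ be a closed convex polyhedral cone containing no line. Then $H_c^j(C_\sigma\cap Q)=0$ for $j>\rk\sigma$, and $(C_\sigma,C_\sigma\setminus Q)$ is acyclic below $r-\rk\sigma$.
\end{lemma}

\begin{proof}
The fibres of $C_\sigma\cap Q\to\mathfrak a/\sigma^\perp$ are closed convex sets without lines, so their $H_c^q$ vanishes for $q>0$. The target has dimension $\rk\sigma$, and the Leray spectral sequence gives the first claim. The second follows by Alexander duality.
\end{proof}

We need Suslin's stability theorem \cite{su2}. It says that $\pi_{i-1}V_n^0(A)\to\pi_{i-1}V_{n+1}^0(A)$, $i\ge2$, is surjective for $n\ge\mathrm{sr}(A)+i-1$ and bijective for $n\ge\mathrm{sr}(A)+i$. We use it only in the following case, which includes all products of local rings.

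\begin{lemma}[Suslin]\label{suslin}
If $A$ has stable rank one and $n\ge3$, then $V^0_{n-1}(A)\to V^0_n(A)$ is $(n-2)$-connected.
\end{lemma}

For such $A$, the group $K_2(n,A)=\ker(\St_n(A)\to E_n(A))$ therefore lies in the subgroup generated by the $x_{ij}(a)$ with $i,j<n$. Hence it centralizes the last row and column subgroups, and is central.

\begin{corollary}\label{finite}
Let $A$ be a finite ring and $n\ge3$. Then $\St_n(A)$ is finite, and $H^j(X_n(A),W)=0$ for $j\le n-2$ and every complex representation $W$ of $\St_n(A)$ without invariant vectors.
\end{corollary}

\begin{proof}
Finiteness is \cite[Proposition 4.5]{ra}. It remains to show that $\St_n(A)$ acts trivially on $H_j$ of the universal cover of $X_n(A)$ for $j\le n-2$. This is clear for $n=3$. For $n\ge4$, Lemma \ref{suslin} shows that every class comes from the universal cover of $X_{n-1}(A)$. The group $\St_{n-1}(A)$ normalizes the last column subgroup. So for $g=x_{1n}(a)$, the prisms $(h_0,\dots,h_i,gh_i,\dots,gh_p)$ show that $g$ fixes the class. These elements generate $\St_n(A)$ as a normal subgroup.
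\end{proof}

\section{Hemisphere complexes over rings}\label{hemi}

Let $A\ne0$ be a ring, $\bar M$ an $A$-module and $\Lambda=A\oplus\bar M$ the square-zero extension. Cut $[n]$ into $f+1$ intervals, called \emph{blocks}. Let $N\le\GL_n(\Lambda)$ consist of the block upper unitriangular matrices whose off-diagonal entries lie in $\bar M$ in the first row and in $A$ in the other rows.

Let $\Sigma$ be the complex of flags of nonempty proper subsets $J\subset[n]$. It triangulates the sphere of $\mathfrak a$ through the indicator vectors $1_J$. Identify $J$ with the coordinate submodule $\Lambda^J$, and let $\Delta=N\Sigma$ be the resulting complex of flags of submodules. A vertex $u\Lambda^J$ determines $J$, its \emph{type}, as one sees modulo a maximal ideal.

Call $J$ \emph{$\sigma$-stable} if $ij\in\sigma$ and $j\in J$ imply $i\in J$. The flags of $\sigma$-stable sets form a subcomplex $\Sigma_\sigma$, which triangulates the sphere of $\overline C_\sigma$. Suppose that $D\colon\mathfrak a\to\mathbb R$ is continuous and linear on each face. Then the subcomplex of $\Sigma_\sigma$ spanned by the $J$ with $D(1_J)<0$ is homotopy equivalent to $\overline C_\sigma\cap\{D<0\}$. In particular, it is contractible or empty if $D$ is convex.

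\begin{lemma}\label{orbit}
Let $N'=N\cap U_\tau(\Lambda)$ for a pattern $\tau$, and let $\Sigma'\subset\Sigma$ be a subcomplex. Naturally in $\Sigma'$, the augmented chain complex $\tilde C_*(N'\Sigma')$ is quasi-isomorphic to a finitely filtered complex with quotients $T_\sigma\otimes\tilde C_*(\Sigma'\cap\Sigma_\sigma)$. Here $T_\sigma$ is a free complex that is acyclic below $\rk\sigma$. In particular, $\Delta$ is acyclic below $n-2$, and $\tilde H_{n-2}(\Delta)$ is generated by the translates of $\Sigma$.
\end{lemma}

\begin{proof}
Form the double complex spanned by the pairs $(F,s)$, where $F\in\Sigma'\cup\{\emptyset\}$ and $s\in EN'$ has all its quotients in the stabilizer of $F$. Its homology in the direction of $s$ is $\tilde C_*(N'\Sigma')$. Filter by the support of $s$ and use Lemma \ref{supp}. For $\Sigma'=\Sigma$, only $\sigma=\emptyset$ contributes.
\end{proof}

Fix $\xi\in\mathbb R^n$ with
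\begin{equation}\label{xi}
\xi_1>0,\qquad\xi_2\ge\dots\ge\xi_n,\qquad\textstyle\sum\xi_i=0 .
\end{equation}
Write $\xi(J)=\sum_{i\in J}\xi_i$. Let $\Sigma^-$, $\Sigma^0$ and $\Sigma^{\le}$ be the subcomplexes spanned by the $J$ with $\xi(J)<0$, $=0$ and $\le0$. Put $\Delta^-=N\Sigma^-$ and $\Delta^{\le}=N\Sigma^{\le}$. The next result is an analogue over rings of Schulz's theorem \cite{sc} for buildings.

\begin{proposition}\label{hemisphere}
The complex $\Delta^-$ is acyclic below $f-1$.
\end{proposition}

\begin{proof}
We use induction on $n$. Let $\xi'$ be a small generic perturbation of $\xi$ with sum zero. If $\rk\sigma<r$, some proper nonempty set and its complement are both $\sigma$-stable, and $\xi'$ is negative on one of them. By Lemma \ref{orbit}, the complex $\Delta^-$ defined by $\xi'$ is acyclic below $n-2$. It lies between $\Delta^-$ and $\Delta^\le$, and $n-2\ge f-1$. So it suffices to prove that $\tilde H_j(\Delta^-)\to\tilde H_j(\Delta^\le)$ is injective for $j\le f-2$.

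\emph{Step 1: a filtration.} A flag $F\in\Sigma^0\cup\{\emptyset\}$ with $l$ members cuts $[n]$ into $l+1$ consecutive differences, its \emph{parts}. A part is \emph{null} if $\xi$ vanishes identically on it. Let $\pi(F)$ be the partition of $[n]$ obtained by splitting the null parts into singletons. The \emph{weight} of $F$ is the number of classes of $\pi(F)$. Call $F$ \emph{reduced} if no two consecutive parts are null. Deleting a member between two null parts preserves the weight, and deleting any other member lowers it.

Let $\Delta_w\subset\Delta^\le$ consist of the simplices whose face of type in $\Sigma^0$ has weight at most $w$. Thus $\Delta_1=\Delta^-$. Let $L_F\le N$ be the subgroup of matrices that are block diagonal for the parts of $F$. The link of $F$ in $\Delta$ is $L_F\,\mathrm{lk}_\Sigma(F)$. It is the join of the complexes $\Delta(S)$ defined by restricting the blocks to the parts $S$ of $F$. For $w\ge2$, the complex $C_*(\Delta_w,\Delta_{w-1})$ is therefore a sum, over the translates of the reduced flags $F$ of weight $w$, of the augmented chain complexes of the joins
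\begin{equation}\label{join}
\mathop{\ast}_{S\text{ not null}}\Delta^-(S)\ \ast\mathop{\ast}_{S\text{ null}}\Delta(S),
\end{equation}
shifted up by $l$.

If $S$ is not null, then $\xi|_S$ satisfies \eqref{xi}. So $\Delta^-(S)$ is acyclic below $\beta_S-2$, where $\beta_S$ is the number of blocks meeting $S$. If $S$ is null, then $\Delta(S)$ is acyclic below $|S|-2$. Hence the summand of $F$ is acyclic below $\beta-2$, where $\beta$ is the number of pairs consisting of a block and a class of $\pi(F)$ that meet. We have $\beta\ge f+1$, with equality only if $\pi(F)$ splits no block.

It remains to prove that the boundary map
\[
H_{f-1}(\Delta_w,\Delta_{w-1})\to\tilde H_{f-2}(\Delta_{w-1})
\]
is zero. Let $Z(F)$ be the image of the summands of the translates of $F$. Let $Z(\pi)$ be the sum of the $Z(F)$ with $\pi(F)=\pi$. We know that $Z(\pi)=0$ if $\pi$ splits a block.

\emph{Step 2.} Suppose that $\pi$ splits no block, that $j\ge2$, and that $j$ and $j+1$ lie in different classes of $\pi$, not both singletons. Let $s$ be the transposition $(j,j+1)$. We claim that
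\begin{equation}\label{claim}
Z(\pi)=0\ \text{ if }\xi_j>\xi_{j+1},\qquad Z(\pi)\subset Z(s\pi)\ \text{ if }\xi_j=\xi_{j+1}.
\end{equation}

Put $g=e_{j+1,j}(1)$ and $e=e_{j,j+1}(1)\in N$. If a flag $F\in\Sigma$ has a member containing $j$ but not $j+1$, then $gF=e\cdot sF$. Otherwise $gF=F$. Thus $g$ maps $\Sigma$ into $\Delta$ and does not increase $\xi$ on types.

Let $\Sigma(\pi)\subset\Sigma^0$ consist of the flags of unions of classes of $\pi$. For $F\in\Sigma(\pi)\cup\{\emptyset\}$, put $g_F=g$ if $j$ and $j+1$ lie in different parts of $F$, and $g_F=1$ otherwise. In the first case $gL_Fg^{-1}\subset N$. Indeed, conjugation by $g$ adds row $j$ to row $j+1$ and subtracts column $j+1$ from column $j$, and the blocks of $j$ and $j+1$ lie in different parts. Define subcomplexes of $\Delta^-$ by
\[
K_F=g_FL_F\,(\mathrm{lk}_\Sigma(F)\cap\Sigma^-)\ \subset\ K'_F=g_FL_F\,\Sigma^- .
\]
Both grow when $F$ is replaced by a subflag $F'$. In the only case that is not obvious, $g_F=g$ and $g_{F'}=1$, and then $L_{F'}$ contains $e$ and $gL_Fg^{-1}$. Note that $K_\emptyset=K'_\emptyset=\Delta^-$.

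The inclusion $K_F\subset K_F'$ is a homology isomorphism, by Lemma \ref{orbit} for $L_F$. To see this, let $\sigma$ be a pattern with no relations between different parts of $F$. Then $\Sigma^-\cap\Sigma_\sigma$ and $\mathrm{lk}_\Sigma(F)\cap\Sigma^-\cap\Sigma_\sigma$ are both contractible if some part contains a $\sigma$-stable set with $\xi<0$. Otherwise both are empty.

Let $\mathcal K$ be the chain complex spanned by the formal joins $F*\tau$, with $F\in\Sigma(\pi)\cup\{\emptyset\}$ and $\tau\in K_F\cup\{\emptyset\}$. Define $\mathcal K'$ in the same way. Filter both by the weight of $F$. Then $\mathcal K\to\mathcal K'$ is a filtered quasi-isomorphism.

Let $-F$ be the flag of complements of the members of $F$. As $K'_{-F}=K'_F$, the map $F\mapsto-F$ defines a filtered involution $\iota$ of $\mathcal K'$, which is the identity on $\mathcal K'_1=\tilde C_*(\Delta^-)$. The higher graded pieces of $\mathcal K$ are described by \eqref{join}, with $\Delta(S)$ replaced by the sphere $\Sigma(S)$ for null $S$. So they are acyclic below $f-1$. Hence $H_{f-2}(\mathcal K_1)\to H_{f-2}(\mathcal K_{w-1})$ is onto, and $\iota$ acts trivially on the target. It follows that
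\begin{equation}\label{anti}
\partial z=\partial\iota z\quad\text{for all }z\in H_{f-1}(\mathcal K,\mathcal K_{w-1}).
\end{equation}

Now apply the filtered chain map $\mathcal K\to\tilde C_*(\Delta_w)$, $F*\tau\mapsto gF*\tau$. Let $F$ be reduced, with $\pi(F)=\pi$ and $gF=F$. Then $g$ fixes the link of $F$ pointwise. By Lemma \ref{orbit} and the K\"unneth formula, the images of the classes $z$ in the summand of $F$ generate $H_{f-1}$ of the corresponding summand \eqref{join} as an $L_F$-module. The class $\iota z$ lies in the summand of $-F$, and $g(-F)=e\cdot s(-F)$. If $\xi_j>\xi_{j+1}$, the members of $-F$ that separate $j$ from $j+1$ are sent into $\Delta^-$. The weight then drops, so $\iota z$ maps to zero, and \eqref{anti} gives $Z(F)=0$. If $\xi_j=\xi_{j+1}$, then \eqref{anti} gives $Z(F)\subset Z(s(-F))$.

The same argument with $g=1$ gives $Z(F)=Z(-F)$. Since $g$ fixes one of $F$ and $-F$, this proves \eqref{claim}.

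\emph{Step 3.} Suppose that $Z(\pi)\ne0$ for some $\pi$. By \eqref{claim}, the set of all such partitions is invariant under the permutations of $\{2,\dots,n\}$ that preserve $\xi$. In each of them, $j$ and $j+1$ lie in one class whenever $j\ge2$ and $\xi_j>\xi_{j+1}$. If $\xi$ takes at least two values on $\{2,\dots,n\}$, it follows that this whole set lies in one class. As $\pi$ has at least two classes, $\{1\}$ is then a class. If $\xi$ takes one value on this set, that value is negative. In both cases $\xi$ has nonzero sum on some class of $\pi$, which is a contradiction.
\end{proof}

We will apply this to a family of subsets that is only close to a hemisphere. Given numbers $c_i^-\le c_i^+$ $(2\le i\le n)$, consider the convex function
\[
D(\theta)=\sum_{i\ge2}\max\{c_i^-(\theta_i-\theta_1),\,c_i^+(\theta_i-\theta_1)\}.
\]
It is linear on each face. Write $D(J)=D(1_J)$.

\begin{corollary}\label{local}
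Suppose that some $\xi$ as in \eqref{xi} has the property that $D(J)$ and $\xi(J)$ have the same sign whenever $\xi(J)\ne0$. Let $BN^D\subset BN$ consist of the simplices whose quotients stabilize a common $\Lambda^J$ with $D(J)<0$. Then $(BN,BN^D)$ is acyclic below $f$, with any local coefficients.
\end{corollary}

\begin{proof}
Let $\Delta^D\subset\Delta$ be spanned by the types with $D(J)<0$, so that $\Delta^-\subset\Delta^D\subset\Delta^\le$. Filter $\Delta^D$ by weight. The summands are given by \eqref{join}, except for the null parts. For a null part $S$ lying between $J$ and $J\cup S$, the factor $\Delta(S)$ is replaced by the subcomplex spanned by the types $K\subset S$ with $D(J\cup K)<0$.

As $1\notin S$, we have $D(J\cup K)=D'(1_K)$ for proper nonempty $K\subset S$, where
\[
D'(\theta)=\sum_{i\in S}c_i\theta_i+D(J)\max\theta-D(J\cup S)\min\theta
\]
and $c$ is one of $c^\pm$. The numbers $D(J)$ and $D(J\cup S)$ are nonpositive and not both zero. So $D'$ is concave and the cone $\{D'\ge0\}$ contains no line. By Lemmas \ref{convex} and \ref{orbit}, the new factor is still acyclic below $|S|-2$.

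Thus $(\Delta^D,\Delta^-)$ is acyclic below $f-1$, and so is $\Delta^D$. Since $D$ is convex, the double complex of Lemma \ref{orbit}, without $F=\emptyset$, also computes the homology of the preimage of $BN^D$ in $EN$. The corollary follows.
\end{proof}

\section{Shortening of chains}\label{short}

Let $P=\Z[x_1,\dots,x_k]$. For $0\ne p\in P$, let $|p|_0$ be $\log_2$ of the sum of the absolute values of the coefficients of $p$. For $1\le\nu\le k$, let $|p|_\nu$ be the degree in $x_\nu$. Put $|0|_\nu=0$. The \emph{size} of $p$ is $|p|=\max_\nu|p|_\nu$. Sizes of matrices are maxima over entries, and sizes of simplices are maxima over quotients. Let $V_n[m]\subset V_n(P)$ consist of the simplices of size at most $m$.

\begin{definition}
Let $Y,Y',Y''$ be $\Gamma$-invariant subcomplexes of $E\Gamma$. An \emph{$L$-deformation} of $Y$ in degrees $\le d$, inside $Y''$ and into $Y'$, is a family of equivariant maps $H\colon C_j(Y)\to C_{j+1}(Y'')$, $j\le d$, with the following properties. The map $\varphi=1-\partial H-H\partial$ has values in $C_j(Y')$. For each simplex $s$, the chain $Hs$ is a signed sum of at most $L$ simplices, and each of its vertices is joined to $s$ by at most $L$ edges of $Y''$.
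\end{definition}

The goal of this section is the following.

\begin{proposition}\label{halve}
For $n\ge2$ there is $L$ such that, for all $m\ge L$, the complex $V_n[2m]$ has an $L$-deformation in degrees $\le n-2$, inside $V_n[Lm]$ and into $V_n[m]$, which vanishes on $V_n[m/L]$.
\end{proposition}

Uniform bounds will come from compactness. Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$.

\begin{lemma}\label{compact}
For each parameter $\lambda$, let $Y^0_\lambda(L)\subset\dots\subset Y^{d+1}_\lambda(L)\subset Y_\lambda(L)$ be invariant subcomplexes of some $E\Gamma_\lambda$, increasing with $L\in\mathbb N$. For a sequence $(\lambda_l)$, put $Y_\omega=\bigcup_L\prod_\omega Y_{\lambda_l}(L)$, and define $Y^j_\omega$ likewise. Suppose that $H_j(Y_\omega,Y^j_\omega)\to H_j(Y_\omega,Y^{j+1}_\omega)$ is zero for all sequences and all $j\le d$. Then for every $L$ there is $L'$ such that every $Y_\lambda(L)$ has an $L'$-deformation in degrees $\le d$, inside $Y_\lambda(L')$ and into $Y^{d+1}_\lambda(L')$, which vanishes on $Y^0_\lambda(L)$.
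\end{lemma}

\begin{proof}
Suppose that $H$ has been constructed in degrees $<j$ with uniform bounds, and that $\varphi$ maps into $Y^j$. For a $j$-simplex $s$, the chain $s-H\partial s$ is a cycle modulo $Y^j$ with boundedly many terms. It bounds modulo $Y^{j+1}_\lambda(L')$ a chain with at most $L'$ terms in $Y_\lambda(L')$, for some $L'$ independent of $\lambda$ and $s$. Otherwise a sequence of counterexamples would contradict the hypothesis.

Discard the connected components of this chain that do not meet the cycle, and call the result $Hs$. Do this for one simplex in each orbit, taking $Hs=0$ when $s\in Y^0_\lambda(L)$.
\end{proof}

We first shorten a single row, in a single variable. Let $A\neq0$ be a ring and $M$ an $A[T]$-module, exhausted by $A$-submodules $M_0\subset M_1\subset\cdots$. Assume that $TM_j\subset M_{j+1}$, and that $T\colon M_j/M_{j-1}\to M_{j+1}/M_j$ is bijective for $j\ge1$. Elements of $M_j$ are said to have degree at most $j$.

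Consider the Volodin space of the group of matrices $\left(\begin{smallmatrix}1&w\\0&g\end{smallmatrix}\right)$ with $w\in M^b$ and $g\in\GL_b(A[T])$. Let $y\in\Z^{b+1}$, with $y_1=0$ and all other $y_i<0$. Let $Y_y$ consist of the simplices whose quotients have $(i,j)$ entry of degree at most $y_i-y_j$, for all $i\ne j$. A negative bound means that the entry is zero. For a set $K$ of such points, put $Y_K=\bigcup_{y\in K}Y_y$.

\begin{lemma}\label{morse}
There is $\kappa=\kappa(b)$ with the following property. For each integer $N\ge1$ there are finite sets $K_0,\dots,K_l$, independent of $A$ and $M$, such that:
\begin{enumerate}
\item[(i)] $(0,-N,\dots,-N)\in K_0$, and every $K_p$ contains a point with $y_2=\dots=y_{b+1}$;
\item[(ii)] $|y_i-y_j|\le\kappa\sqrt N$ on every $K_p$ for $i,j\ge2$, and $|y_i|\le\kappa\sqrt N$ on $K_l$;
\item[(iii)] for each $p<l$, either $K_p\subset K_{p+1}$, or $K_p\supset K_{p+1}$ and $(Y_{K_p},Y_{K_{p+1}})$ is acyclic below $b$.
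\end{enumerate}
\end{lemma}

\begin{proof}
Let $C$ be a large constant depending on $b$. Choose $\eta_i\in(0,1)$ and $\rho\in(b,b+1)$, and put
\[
\phi_s(y)=\sum_{i\ge2}(y_i+s+\eta_i)^2,\qquad K(s)=\{y\mid\phi_s(y)\le\rho+C(N-s)\}.
\]
Let $s$ decrease from $N$ to $s_1=2+\sqrt{\rho+CN}$, and let the $K_p$ be the successive values of $K(s)$. If $N\le s_1$, take just the point $(0,-N,\dots,-N)$. Then (i) and (ii) hold.

For generic $\eta$ and $\rho$, at most one lattice point lies on the boundary of the ball at any time. So it remains to treat the pair $(Y_K,Y_{K\setminus\{y\}})$, where $K=K(s)$ and $y$ leaves at time $s$. This point is the unique maximum of $\phi_s$ on $K$.

Put $\xi^0_i=2(y_i+s+\eta_i)$ for $i\ge2$, and $\xi^0_1=-\sum_{i\ge2}\xi_i^0$. Differentiating in $s$ shows that $\xi^0_1\ge C$. Define $D$ with $c_i^\pm=\xi_i^0\pm1$. Normalize $y+1_J$ to have first coordinate zero. Then
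\[
D(J)=\phi_s(y+1_J)-\phi_s(y),\qquad|D(J)-\xi^0(J)|\le b .
\]

A simplex of $Y_y$ lies in $Y_{K\setminus\{y\}}$ if and only if it lies in some $Y_{y+1_J}$ with $D(J)<0$. Indeed, suppose that it lies in $Y_{y'}$ with $\phi_s(y')<\phi_s(y)$. Modulo constants, write $y'-y$ as the sum of the indicators of its superlevel sets $J_a$. The simplex satisfies the degree bounds for every $y+1_{J_a}$. By convexity, $\sum_a D(J_a)=D(y'-y)\le\phi_s(y')-\phi_s(y)<0$.

Consider the following homogeneous linear conditions on a vector $\xi$ with sum zero:
\begin{itemize}
\item $\xi(J)=0$ if $|\xi^0(J)|\le b$;
\item $\xi(J)$ is zero or has the sign of $\xi^0(J)$, for all other $J$;
\item $\xi_i\ge\xi_j$ whenever $i,j\ge2$ and $y_i\ge y_j$.
\end{itemize}
The vector $\xi^0$ violates each of them by at most $b+2$, and only finitely many such systems exist. By Hoffman's error bound \cite{ho}, there is a solution $\xi$ whose distance from $\xi^0$ is bounded in terms of $b$. For large $C$ we get $\xi_1>0$. Moreover, $D(J)$ has the sign of $\xi(J)$ whenever $\xi(J)\ne0$.

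Apply Lemma \ref{fan} to $Y_y$ and $Y_y\cap Y_{K\setminus\{y\}}$, with $\Omega=\{\theta\mid\theta_i>\theta_j\text{ whenever }y_i>y_j\}$. Let $F\subset\Omega$ be a face. Renumber $2,\dots,b+1$ so that the coordinates on $F$ are nonincreasing. Then $\xi$ satisfies \eqref{xi}.

The elements of $U_F$ that obey the degree bounds for $y$ form a group. Taking the terms of degree exactly $y_i-y_j$ maps this group onto a group as in Section \ref{hemi}, with $\bar M=M_1/M_0$ and $f=\dim F$. The pair belonging to $F$ is the pullback of the pair in Corollary \ref{local}. So it is acyclic below $\dim F$. It enters Lemma \ref{fan} with a shift by $b-\dim F$, which proves (iii).
\end{proof}

Now let $\Gamma$ be the group of matrices $\left(\begin{smallmatrix}I_q&w\\0&g\end{smallmatrix}\right)$ over $P$, with $g\in\GL_b(P)$. Let $h=(h_0,\dots,h_k)$. Let $Y(h;\mu)$ consist of the Volodin simplices of $\Gamma$ whose quotients satisfy $|w|_\nu\le h_\nu$ for all $\nu$, and $|g|\le\mu$. A number in place of a vector stands for a constant vector, and $\mathbf e_\nu$ is a basis vector.

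\begin{lemma}\label{push}
Given $b,q,N$, there is $L$ with the following property. Let $0\le\nu\le k$ and $h\ge0$, let $t\ge1$ be an integer, and let $\mu\ge\log_2(2+t+\sum h_i)$. Put $\mu'=\kappa\sqrt N\,t+L\mu$. Then $Y(h+Nt\,\mathbf e_\nu;\mu)$ has an $L$-deformation in degrees $<b$, inside $Y(h+Lt+L\mu;\mu')$ and into $Y(h+\mu';\mu')$, which vanishes on $Y(h;\mu)$.
\end{lemma}

\begin{proof}
Put $\tau=2^t$ if $\nu=0$, and $\tau=x_\nu^t$ otherwise. Enlarge $\Gamma$ by allowing $g\in\GL_b(P[T])$, with $T$ acting on $w$ as $\tau$. For a sequence of parameters $(h,t,\mu)$, define subsets of the ultrapowers of $P$ and $P^q$ by
\begin{align*}
A&=\{p\mid|p|=O(\mu)\},\\
M_j&=\{p\mid|p|_\nu\le h_\nu+jt+O(\mu),\ |p|_i\le h_i+O(\mu)\text{ for }i\ne\nu\}.
\end{align*}
Multiplication by $\tau$ is injective on $M_j/M_{j-1}$ for $j\ge1$, as it adds $t$ to $|\cdot|_\nu$. It maps onto $M_{j+1}/M_j$, by division with remainder in $M_1$. For $\nu=0$ we divide each coefficient, and use that the logarithm of the number of monomials is $O(\mu)$.

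So Lemma \ref{morse} applies. Replacing $O(\mu)$ by $L\mu$ defines complexes $Y_{K_p}(L)$ for each parameter. Apply Lemma \ref{compact} to each step with $K_p\supset K_{p+1}$, taking all $Y^j$ equal to $Y_{K_{p+1}}$. Compose these finitely many deformations and substitute $T=\tau$. The size bounds follow from Lemma \ref{morse}(ii). By Lemma \ref{morse}(i), $Y(h;\mu)$ lies in every $Y_{K_p}$, so the deformation vanishes on it.
\end{proof}

Let $m_l\to\infty$. Let $\RR$ be the subring of the ultrapower of $P$ given by the sequences with $|p_l|=O(m_l)$. Put $\|p\|_\nu=\lim_\omega|p_l|_\nu/m_l$ and $\|p\|=\max_\nu\|p\|_\nu$. Then
\[
\|p+p'\|_\nu\le\max(\|p\|_\nu,\|p'\|_\nu),\qquad\|pp'\|_\nu\le\|p\|_\nu+\|p'\|_\nu .
\]
Define $\YY(h;\delta)$ like $Y(h;\mu)$, but over $\RR$, with $\|\cdot\|$ and strict inequalities.

Consider a family of pairs that increases with $\varepsilon>0$. We call it \emph{pro-acyclic below $d$} if for each $\varepsilon$ there is $\delta$, independent of $(m_l)$, such that the inclusion from $\delta$ to $\varepsilon$ is zero on $H_j$ for $j<d$. This property is preserved under extensions of chain complexes.

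\begin{lemma}\label{rows}
Suppose that $b=1$, or that Proposition \ref{halve} holds for $n=b$. Then $(\YY(\infty;\varepsilon),\YY(\varepsilon;\varepsilon))$ is pro-acyclic below $b$.
\end{lemma}

\begin{proof}
For $b=1$ this is clear, as the subcomplex contains all vertices. Let $b\ge2$, and let $L$ be given by Proposition \ref{halve}. After rescaling $(m_l)$, we may assume that $\varepsilon=1$.

Choose $\varepsilon_1>0$ with $(k+1)(2L^2+1)\varepsilon_1<1/4$. Apply Lemma \ref{push} with $N$ large, $t=\lceil m_l/2N\rceil$ and $\mu=\delta_1m_l$, where $\delta_1<\varepsilon_1$ is so small that $\lim\mu'/m_l<\varepsilon_1$. These choices do not depend on $h$.

Next apply Proposition \ref{halve} at the scales $\varepsilon_1m_l,\varepsilon_1m_l/2,\dots$, finitely many times. In degrees $\le b-2$, this gives a deformation $H$ of the simplices of $V_b(\RR)$ of norm $<\varepsilon_1$ into those of norm $<\delta_1$. It stays in norm $<1$, and it moves vertices by matrices of norm at most $2L^2\varepsilon_1$. It vanishes in norm $<\delta$, for some $0<\delta<\delta_1$.

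Let $\YY^0$ consist of the simplices whose quotients have $w=0$. Let $z$ be a cycle of degree $<b$ in $\YY(h;\delta_1)$ modulo $\YY(\delta;\delta)\cup\YY^0$. Assume that $h\ge1/2$ and that some $h_\nu>1$. By Lemma \ref{push}, $z$ is homologous to a relative cycle in $\YY(h-\frac12\mathbf e_\nu+\varepsilon_1;\varepsilon_1)$.

Write the vertices of a simplex as $\left(\begin{smallmatrix}I&v_i\\0&I\end{smallmatrix}\right)\left(\begin{smallmatrix}I&0\\0&g_i\end{smallmatrix}\right)$. The simplex is then a pair consisting of a tuple $(v_i)$ and a simplex $(g_i)$ of $V_b(\RR)$. By the ultrametric inequality, the bound on $w$ is equivalent to the same bound on all $(v_i-v_j)g_a$. So our complexes are unions of products, and the Eilenberg--Zilber theorem lets us replace products by tensor products.

Modulo $\YY^0$, the first tensor factor has degree at least $1$, so the second has degree at most $b-2$. We can therefore apply $1\otimes H$. It moves our cycle into
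\[
\YY\big(h-\tfrac12\mathbf e_\nu+(2L^2+1)\varepsilon_1;\ \delta_1\big).
\]
We have lowered $\sum h_i$ by at least $1/4$, working inside $\YY(\infty;1)$. After finitely many repetitions the cycle lies in $\YY(1;1)$. This complex also contains $\YY^0\cap\YY(\infty;1)$, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{halve}]
We use induction on $n$, and shorten one row after another. For $B\subset[n]$, let $\VV^B\subset V_n(\RR)$ be defined by the following condition on quotients: in the rows indexed by $B$, all entries have norm $<\varepsilon$, and those outside the columns $B$ are zero. Let $\VV^{(b)}$ be the union of the $\VV^B$ with $|B|=b$.

Since supports have no directed cycles, we have $V_n(\RR)=\VV^{(1)}\supset\dots\supset\VV^{(n)}$, and
\[
C_*(\VV^{(b)},\VV^{(b+1)})=\bigoplus_{|B|=b}C_*\Big(\VV^B,\bigcup_{a\notin B}Z^a\Big),\qquad Z^a=\VV^B\cap\VV^{B\cup\{a\}}.
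\]
We show that each summand is pro-acyclic below $n-1$.

For $a\notin B$, let $Y^a\subset\VV^B$ consist of the simplices for which the off-diagonal entries of row $a$ vanish outside the columns $B$. The $Y^a$ cover $\VV^B$, and $Z^a\subset Y^a$. Let $W\subset\bigcup Z^a$ consist of the simplices of $\VV^B$ for which some fixed row outside $B$ is trivial in all quotients. For a nonempty set $I\subset[n]\setminus B$, put $Y^I=\bigcap_{a\in I}Y^a$ and $Z^I=\bigcap_{a\in I}Z^a$. By Mayer--Vietoris, the summand is resolved by the chain complexes of the pairs
\begin{equation}\label{pair}
\big(Y^I,\ Z^I\cup(W\cap Y^I)\big),
\end{equation}
shifted up by $|I|-1$.

The rows and columns $B\cup I$ give a copy of the group $\Gamma$ over $\RR$, with $q=|I|$. It normalizes the group of matrices whose rows in $B\cup I$ are trivial. It also preserves the condition that any given other row is trivial. Hence \eqref{pair} is a disjoint union of copies of a product
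\[
(\Phi,\Phi')\times\big(\YY(\infty;\varepsilon),\ \YY(\varepsilon;\varepsilon)\cup\YY'\big).
\]
Here $\Phi$ is the Volodin space of the remaining $n-b-|I|$ rows. The subcomplex $\Phi'$ is where one of these rows is trivial, and $\YY'$ is where one of the rows in $I$ is trivial.

Supports in $\Phi\setminus\Phi'$ have rank at least $n-b-|I|$. By Lemma \ref{supp}, the first factor is acyclic below this number. The second factor is resolved by the pairs in which a prescribed set of rows is trivial. Lemma \ref{rows} applies to each of these, so the second factor is pro-acyclic below $b$. The total is
\[
(|I|-1)+(n-b-|I|)+b=n-1 .
\]

Thus $(V_n(\RR),\VV^{(n)})$ is pro-acyclic below $n-1$, where $\VV^{(n)}$ consists of the simplices of norm $<\varepsilon$. Choose $\varepsilon_0<\dots<\varepsilon_{n-1}=1/2$ such that the inclusion from $2\varepsilon_j$ to $\varepsilon_{j+1}$ is zero on homology in these degrees. Apply Lemma \ref{compact} with parameter $m\ge1$ to $Y(L)=V_n[Lm+L]$ and $Y^j(L)=V_n[\varepsilon_jm+L]$. For sequences that are bounded along $\omega$, its hypothesis is trivial. The proposition follows.
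\end{proof}

\section{Invariant vectors of root subgroups}\label{inv}

Let $n\ge3$ and $G=E_n(P)$. In this section $I$ and $J$ denote ideals of finite index in $P$. There are finitely many of each index, and they are closed under products. Put $\hat P=\varprojlim P/I$, a product of local rings. Let $\Gamma_I$ be the normal closure in $G$ of the $e_\alpha(I)$. The group $G/\Gamma_I$ is a quotient of $\St_n(P/I)$, so it is finite.

Define $\RR$ with $m_l=l$, and put $M=\{p\in\RR\mid\|p\|\le1\}$. This is a $P$-module containing $P$, and
\begin{equation}\label{dense}
M=IM+P\quad\text{for every }I.
\end{equation}
Indeed, $I$ contains a positive integer and polynomials $x_\nu^{2a}-x_\nu^a$. Dividing $p_l$ by them leaves a remainder in a fixed finite set, and the quotients have size at most $|p_l|+O(\log l)$.

Let $\HH$ be a unitary representation of $E_n(\RR)$. For a face $F$, let $\HH^F$ be the space of vectors fixed by $e_\alpha(M)$ for all $\alpha\in\sigma_F$. The signed inclusions for pairs of incident faces define a complex
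\[
K^j(\HH)=\bigoplus_{\dim F=r-j}\HH^F .
\]

\begin{proposition}\label{exact}
If $\HH^{\Gamma_I}=0$ for every $I$, then $H^j(K^*(\HH))=0$ for $j\le n-2$.
\end{proposition}

Let $W_\alpha$ be the closure of $\bigcup_I\HH^{e_\alpha(IM)}$, and let $q_\alpha$ be the orthogonal projection onto it.

\begin{lemma}\label{heis}
Let $\alpha\ne-\beta$. Then $q_\alpha$ and $q_\beta$ commute, and $e_\beta(M)$ preserves $W_\alpha\cap W_\beta$. If $\alpha+\beta$ is a root, then $q_\alpha q_\beta\le q_{\alpha+\beta}$.
\end{lemma}

\begin{proof}
We may assume that $\alpha+\beta$ is a root, since otherwise the two root subgroups commute. Let $M^2$ be the additive span of the products of two elements of $M$. Let $\HH_0\subset W_{\alpha+\beta}$ be the closure of $\bigcup_J\HH^{e_{\alpha+\beta}(JM^2)}$. It is invariant under $e_\alpha(M)$ and $e_\beta(M)$. On the subspace indexed by $J$, the groups $e_\alpha(JM)$ and $e_\beta(M)$ commute. So $q_\alpha$ commutes with $e_\beta(M)$ on $\HH_0$. It remains to prove that $q_\alpha q_\beta=0$ on $\HH_0^\perp$.

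Let $v\in\HH_0^\perp$ be a unit vector fixed by $e_\beta(IM)$. Let $\mu$ be its spectral measure for $e_{\alpha+\beta}(M^2)$, a Radon measure on the compact dual of $M^2$. For a character $\chi$, consider the $P$-module
\[
\mathrm{Rad}\,\chi=\{a\in IM\mid\chi(aIM)=1\}.
\]
Let $a\in IM$, and let $z_a$ be the projection onto the invariants of $e_{\alpha+\beta}(aIM)$. Conjugating by $e_\beta(IM)$ and averaging gives $\langle e_\alpha(a)v,v\rangle=\langle z_ae_\alpha(a)v,v\rangle$. Hence
\begin{equation}\label{coef}
|\langle e_\alpha(a)v,v\rangle|\le\|z_av\|^2=\mu\{\chi\mid a\in\mathrm{Rad}\,\chi\}.
\end{equation}

Fix $N$. Some $J$ annihilates all $P$-modules with at most $N$ elements. So if $\mathrm{Rad}\,\chi$ has index at most $N$, then $\chi$ is trivial on $JI^2M^2$. Such characters form a null set, because $v\perp\HH_0$. This set is the intersection, over all $a_0,\dots,a_N\in IM$, of the closed sets where some $a_i-a_j$ $(i\neq j)$ lies in $\mathrm{Rad}\,\chi$. By regularity, a finite intersection has measure less than $1/N$.

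Let $M'$ be the subgroup generated by the finitely many $a_i$ involved. Outside a set of measure $1/N$, the index of $M'\cap\mathrm{Rad}\,\chi$ in $M'$ exceeds $N$. Average \eqref{coef} over a F{\o}lner sequence of $M'$. We find that the projection of $v$ to $\HH^{e_\alpha(M')}$ has squared norm at most $2/N$. As $N$ is arbitrary, $v\perp\HH^{e_\alpha(IM)}$.
\end{proof}

For a pattern $\sigma$, put $W_\sigma=\bigcap_{\alpha\in\sigma}W_\alpha$. By Lemma \ref{heis}, this space is invariant under $e_\alpha(M)$ for $\alpha\in\sigma$. The action of $U_\sigma(P)$ on it extends to a continuous representation of the compact group $U_\sigma(\hat P)$. By \eqref{dense},
\begin{equation}\label{fixed}
\HH^F=(W_{\sigma_F})^{U_F(\hat P)} .
\end{equation}

\begin{lemma}\label{zero}
If $\HH^{\Gamma_I}=0$ for every $I$, then the intersection $W$ of all the $W_\alpha$ is zero.
\end{lemma}

\begin{proof}
By Lemma \ref{heis}, $W=\bigcap_{\alpha\ne-\beta}W_\alpha$ for each $\beta$. So $W$ is $G$-invariant. Suppose that $W\ne0$, and decompose a cyclic subrepresentation as a direct integral of irreducible representations.

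In almost every component, the spectral measure of each $e_\alpha(P)$ is carried by the countable set of characters of the rings $P/I$. Such a component extends to $\St_n(\hat P)$, continuously on each root subgroup. The central subgroup $K_2(n,\hat P)$ acts by scalars. By Gaussian elimination, $E_n(\hat P)$ is a product of finitely many root subgroups. So all orbits are relatively compact, and the component is finite-dimensional. It is then trivial on some $\Gamma_I$. There are only countably many $I$, so some $\HH^{\Gamma_I}$ is nonzero. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exact}]
For a pattern $\sigma$, define a complex like $K^*(\HH)$ by
\[
K_\sigma^j=\bigoplus_{F\subset C_\sigma,\ \dim F=r-j}W_{\sigma_F}.
\]
We first prove that it is exact in degrees $j<r-\rk\sigma$. Its Laplacians are matrices over the unital $C^*$-algebra $\mathcal A$ generated by the $q_\alpha$. It is enough to show that they are invertible in each irreducible representation of $\mathcal A$.

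The algebras generated by the pairs $q_\alpha,q_{-\alpha}$ commute with each other. An irreducible representation of an algebra generated by two projections has dimension at most two. So an irreducible representation of $\mathcal A$ is a finite-dimensional tensor product, with one factor for each pair $\pm\alpha$.

Let $\Psi$ be the set of roots with $q_\alpha\ne0$ in this representation. Suppose that $\alpha,\beta\in\Psi$ and that $\alpha+\beta$ is a root. The three projections act on different factors, so $q_\alpha q_\beta\le q_{\alpha+\beta}$ forces $q_{\alpha+\beta}=1$. Consequently, the product of all $q_\alpha$ in a fixed order is $1$ if $\Psi$ contains every root, and is $0$ otherwise. This product is therefore a projection in $\mathcal A$ lying below every $q_\alpha$. It is zero by Lemma \ref{zero}. Thus $\Psi$ is always a proper set of roots, closed under those sums that are roots.

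In each tensor factor, choose a basis adapted to the ranges of both projections. The complex $K_\sigma^*$ splits as a direct sum over the product basis. A basis vector $v$ contributes the Borel--Moore chain complex of $C_\sigma\cap Q$, where
\[
Q=\{\theta\mid\alpha(\theta)\le0\text{ whenever }v\notin\operatorname{im}q_\alpha\}.
\]
Suppose that $Q$ contains both $\theta\ne0$ and $-\theta$. Then $\Psi$ contains all roots that do not vanish on $\theta$. Every other root is a sum of two of these, which is impossible as $\Psi$ is proper. So $Q$ contains no line, and Lemma \ref{convex} gives the exactness.

Now consider the double complex of continuous cochains
\[
\bigoplus_F C^*_{\mathrm{cts}}(U_F(\hat P),W_{\sigma_F}).
\]
Compact groups have no higher continuous cohomology with unitary coefficients. So by \eqref{fixed}, this double complex computes $H^*(K^*(\HH))$. Filter it by the supports of simplices. Continuous functions extend from closed subsets of profinite sets. Hence the quotient for $\sigma$ is the complex of continuous cochains of $(BU_\sigma(\hat P),\partial BU_\sigma(\hat P))$ with coefficients in $K^*_\sigma$.

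Let $S$ be the set of covering relations of $\sigma$. For a unitary representation $W$ of $U_\sigma(\hat P)$, Mayer--Vietoris computes the relative cohomology from the cube of spaces $W^{U_{\sigma\setminus S'}(\hat P)}$, $S'\subset S$. On $W^{U_{\sigma\setminus S}(\hat P)}$, the averaging projections of the groups $e_\alpha(\hat P)$, $\alpha\in S$, commute. So the cohomology of the cube is their common kernel, placed in degree $|S|\ge\rk\sigma$. This kernel is a natural direct summand of $W$. The quotient for $\sigma$ therefore has no cohomology below $|S|+r-\rk\sigma\ge r$.
\end{proof}

\section{Centrality}\label{cent}

\begin{proposition}\label{central}
For every commutative ring $R$ and $n\ge3$, the group $E_n(R)$ acts trivially on $H_j(V_n^0(R))$ for $j\le n-3$.
\end{proposition}

The proof is by localization, and it needs an excision statement. Let $B$ be a ring and $a$ a variable. Let $B[a][t^{\mathbb Q}]$ be the ring with arbitrary rational powers of $t$. For rational $\eta>0$, put $I_\eta=t^\eta B[a][t^{\mathbb Q_{\ge0}}]$, and let $I=\bigcup_\eta I_\eta$.

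Let $V(I_\eta)\subset V_n(B[a][t^{\mathbb Q}])$ consist of the simplices whose quotients have off-diagonal entries in $I_\eta$. Let $E\subset\mathfrak a^*$ be a subspace and $C\subset E$ a nonzero convex cone. The simplices whose support $\tau$ satisfies $\cone(\tau)\cap E=C$ span a subquotient $\mathcal F_\eta(E,C)$ of $C_*(V(I_\eta))$.

\begin{lemma}\label{elim}
For each $\eta$ there is $\eta'>0$ such that $\mathcal F_\eta(E,C)\to\mathcal F_{\eta'}(E,C)$ is zero on $H_j$ for $j<r-\dim E+\dim C$.
\end{lemma}

\begin{proof}
For $E=\mathfrak a^*$ this follows from Lemma \ref{supp}. We use downward induction on $\dim E$. Choose a root $\gamma\notin E$ having positive inner product with some element of $C$.

Let $\mathcal W\subset\mathcal F$ be the subcomplex where $\gamma\notin\cone(\tau)+E$. Let $\mathcal W^0\subset\mathcal W$ be the subcomplex where also $-\gamma\notin\cone(\tau)+E$. Both $\mathcal F/\mathcal W$ and $\mathcal W/\mathcal W^0$ have finite filtrations with quotients $\mathcal F(E+\mathbb R\gamma,C')$, where $\dim C'>\dim C$. By induction there are $\eta\ge\eta_1\ge2\eta_2>0$ with the following properties in the stated degrees. Every class of $\mathcal F_\eta$ becomes homologous to a class of $\mathcal W_{\eta_1}$. Every class of $\mathcal W_{\eta_1/2}$ becomes homologous in $\mathcal W_{\eta_2}$ to a class of $\mathcal W^0_{\eta_2}$.

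Put $\eta'=\eta_2/4$, $g=e_{-\gamma}(t^{-\eta'})$ and $g'=e_\gamma(-t^{\eta'})$. Suppose that $\gamma\notin\cone(\tau)+E$. Then adjoining $-\gamma$ to $\tau$ creates no cycle, preserves this condition, and does not change $\cone(\tau)\cap E$. So right translation by $g^{\pm1}$ defines chain maps $\mathcal W_\lambda\to\mathcal W_{\lambda-2\eta'}$. Translating a cycle by $g^{-1}$, moving it into $\mathcal W^0$, and translating back, we see that every class of $\mathcal W_{\eta_1}$ is represented in $\mathcal W_{\eta'}$ by $zg$, for a cycle $z$ of $\mathcal W^0_{\eta_2}$.

Suppose that neither of $\pm\gamma$ lies in $\cone(\tau)+E$. Then some $\theta\in C_\tau$ has $\gamma(\theta)=0$, and $(\cone(\tau)+\mathbb R\gamma)\cap E=\cone(\tau)\cap E$. So the usual prism shows that $zg$ and $zgg'$ are homologous in $\mathcal F_{\eta'}$.

Finally, $gg'=wg^{-1}$, where $w$ is a monomial matrix inducing the reflection $s_\gamma$. The supports in $zgg'$ therefore lie in cones $\cone(s_\gamma\tau\cup\{-\gamma\})$. Such a cone meets $E$ inside $\{c\in C\mid\langle c,\gamma\rangle\le0\}$, which is a proper subset of $C$. Hence $zgg'=0$ in $\mathcal F_{\eta'}$.
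\end{proof}

Let $S\to B$ be a ring homomorphism. Then $S\oplus I$ is a ring, and the kernel $G(I)$ of $\GL_n(S\oplus I)\to\GL_n(S)$ does not depend on $S$. Let $V(I)$ be the Volodin space with vertex set $G(I)$. Let $V(I)^\sigma$ consist of the simplices whose support $\tau$ is such that $\sigma\cup\tau$ has no cycle.

Take $E$ to be the span of $\sigma$. A cycle exists exactly when $\cone(\tau)\cap E$ meets $-\cone(\sigma)$ nontrivially. Lemma \ref{elim}, in the limit $\eta\to0$, gives
\begin{equation}\label{morita}
H_j(V(I),V(I)^\sigma)=0\quad\text{for }j\le r-\rk\sigma .
\end{equation}

\begin{lemma}\label{excision}
Let $\mathfrak F_S$ be the homotopy fibre of $V_n(S\oplus I)\to V_n(S)$ over $1$. Then $H_j(\mathfrak F_S,V(I))=0$ for $j\le r-1$.
\end{lemma}

\begin{proof}
The decomposition $\GL_n(S\oplus I)=G(I)\cdot\GL_n(S)$ embeds $V_n(S\oplus I)$ in $EG(I)\times V_n(S)$. Over a simplex $h=(h_0,\dots,h_p)$ with support $\sigma$ lies $V_h=h_0V(I)^\sigma h_0^{-1}$. Let $\mathcal P\to V_n(S)$ be the path fibration. There is a spectral sequence
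\[
E^2_{p,q}=H_p(\mathcal P,\,h\mapsto H_q(V_h))\ \Longrightarrow\ H_{p+q}(\mathfrak F_S).
\]

Let $q\le r-2$. The group $U_\sigma(S)$ acts on $V(I)^\sigma$ by conjugation. By \eqref{morita} in rank one, each $e_\alpha(S)$ acts on $H_q(V(I))$. By \eqref{morita} in rank two, these actions satisfy the Steinberg relations. So $H_q(V(I))$ defines a local system on $X_n(S)$, and this system is constant on the contractible space $\mathcal P$.

The system $H_q(V_h)$ maps to this local system. By \eqref{morita}, the kernel is zero where $\rk\sigma<r-q$, and the cokernel is zero where $\rk\sigma\le r-q$. Filter by supports and use Lemma \ref{supp}. The kernel has no homology in degrees $<r-q$, and the cokernel has none in degrees $\le r-q$. Hence $E^2_{0,q}=H_q(V(I))$, and $E^2_{p,q}=0$ for $p>0$ and $p+q\le r-1$.

By Lemma \ref{supp} again, any two vertices of $\mathcal P$ are joined by edges whose supports have rank at most one. By \eqref{morita}, $H_{r-1}$ over such an edge maps onto $H_{r-1}$ over each endpoint. So $H_{r-1}(V(I))$ maps onto $E^2_{0,r-1}$, and the lemma follows.
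\end{proof}

\begin{proof}[Proof of Proposition \ref{central}]
Let $z$ be a cycle of degree $j\le n-3$. We may assume that $j\geq1$. The cycle is carried by a finite connected subcomplex $Z\subset V_n^0(R)$ of dimension at most $n-3$ that contains $1$.

Let $B=R_{\mathfrak m}$ for a maximal ideal $\mathfrak m$. For $S=R$ and $S=B$, let $\mathcal E_S\to Z$ be the homotopy pullback of $V_n(S\oplus I)\to V_n(S)$. By Lemma \ref{excision}, the relative homology of $\mathfrak F_R\to\mathfrak F_B$ vanishes in degrees $\le r-1$. So $H_j(\mathcal E_R)\to H_j(\mathcal E_B)$ is injective.

The map $V_n(S\oplus I)\to V_n(S)$ has two sections: the inclusion, and its left translate by $g=e_{1n}(at)$. Over $V^0_{n-1}(B)$ they are vertically homotopic, by the prisms used in Corollary \ref{finite}. By Lemma \ref{suslin}, the map $Z\to V^0_n(B)$ is homotopic to a map into $V^0_{n-1}(B)$. So the two sections of $\mathcal E_B\to Z$ are homotopic. It follows that $gz=z$ in $H_j(V_n(R\oplus I))$.

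This equality involves only the powers of some $\tau=t^{1/N}$. The ring $R\oplus\tau B[a,\tau]$ is the filtered colimit of copies of $R\oplus\tau R[a,\tau]$ under the maps $\tau\mapsto s\tau$, $s\notin\mathfrak m$. So for some $s\notin\mathfrak m$, the element $e_{1n}(as^N\tau^N)$ fixes the class of $z$ over $R\oplus\tau R[a,\tau]$. Specialize $\tau$ to $1$ and $a$ to any element of $R$. Then $e_{1n}(s^NR)$ fixes the class of $z$ over $R$.

The elements $c\in R$ such that $e_{1n}(cR)$ fixes this class form an ideal, and we have shown that it lies in no maximal ideal. So $e_{1n}(R)$ acts trivially on $H_j(V_n^0(R))$. Its normal closure is $E_n(R)$.
\end{proof}

\section{Proofs}

\begin{theorem}\label{volodin}
Let $R$ be a finitely generated commutative ring and $n\ge3$. Let $\HH$ be a unitary representation of $E_n(R)$ without nonzero invariant vectors. Then $H^d(X_n(R),\HH)=0$ for $d\le n-2$.
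\end{theorem}

\begin{proof}
We may assume that $d\ge1$. We first treat $R=P$. Put $V=V_n^0(P)$, and regard cochains on $X_n(P)$ as $G$-equivariant cochains on $V$. Write $V[m]=V\cap V_n[m]$, and let $|c|_m$ be the supremum of $\|c\|$ on $V[m]$. It is finite, as $V[m]$ has finitely many orbits in each degree.

\emph{Step 1: averaging.} Let $(\HH_m)_{m\in\mathbb N}$ be unitary representations of $G$. Their ultraproduct $\HH_\omega$ is a representation of $E_n(\RR)$. For an invariant subcomplex $Y\subset V$, let $\mathcal C(Y,\lambda)$ be the Banach ultraproduct of the complexes of equivariant $\HH_m$-valued cochains on $Y\cap V[\lambda m]$, with the supremum norms. We claim that there is $\lambda_0=\lambda_0(n,k)$ such that
\begin{equation}\label{restr}
H^d(K^*(\HH_\omega))=0\ \Longrightarrow\ H^d\mathcal C(V,\lambda_0)\to H^d\mathcal C(V,1)\text{ is zero.}
\end{equation}

Let $F$ be a face, numbered so that $U_F$ is upper triangular, and put $m'=\lceil\lambda m\rceil$. Consider the box of all $u\in U_F(P)$ whose $(i,j)$ entry has partial degrees at most $(j-i)m'$ and coefficients of absolute value at most $8^{(j-i)m'}$. Left multiplication by an element of $U_F(P)$ of size at most $m'$ preserves the degree bounds. It changes each coefficient by at most $n4^{-m'}$ times its bound, and the number of coefficients is polynomial in $m'$. So the box is asymptotically invariant, uniformly in that element.

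For a cocycle $c$ of degree $q>0$, let $\beta(g_1,\dots,g_q)$ be the average of $c(g_1u,g_1,\dots,g_q)$ over the box. Then $d\beta=c+o(1)$ on simplices of size at most $\lambda m$. Hence $H^q\mathcal C(V_F,\lambda_1\lambda)\to H^q\mathcal C(V_F,\lambda)$ is zero for $q>0$, with $\lambda_1=\lambda_1(n,k)$.

Lemma \ref{fan} holds simplex by simplex with uniform bounds. So it gives spectral sequences
\[
E_1^{p,q}(\lambda)=\bigoplus_{\dim F=r-p}H^q\mathcal C(V_F,\lambda)\ \Longrightarrow\ H^{p+q}\mathcal C(V,\lambda).
\]
Put $\lambda_0=2\lambda_1^n$. The restriction of a class of degree $d$ from $\lambda_0$ to $2$ comes from the row $E_1^{*,0}(2)$. We have inclusions $E_1^{*,0}(2)\subset K^*(\HH_\omega)\subset E_1^{*,0}(1)$. The second holds because a unitriangular matrix is a product of elementary matrices with the same entries. This proves \eqref{restr}.

\emph{Step 2: iteration.} Let $\varphi_m$ be the chain maps of Proposition \ref{halve}, and put $\psi_m=\varphi_m\varphi_{2m}\varphi_{4m}\cdots$. On any given simplex, almost all factors are the identity. In degrees $\le n-2$, we obtain an equivariant map $\psi_m=1-\partial H-H\partial$ from $C_*(V)$ to $C_*(V[m])$. It satisfies $|c\psi_m|_{\lambda_0m}\le L_1|c|_m$, with $L_1$ independent of $m$.

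Call $(\HH,m)$, with $m\ge L$, \emph{good} if every $d$-cocycle $c$ with $|c|_{\lambda_0m}\le1$ admits a cochain $\beta$ on $V[m]$ with
\[
|\beta|_m\le m,\qquad|c-d\beta|_m\le1/(2L_1).
\]
In that case $H^d(X_n(P),\HH)=0$. To see this, start with a cocycle $c_0$. Define successively $c_{i+1}=c_i\psi_m-d\beta_i$, with $\beta_i$ extended by zero, such that
\[
|c_{i+1}|_m\le|c_i|_m/2,\qquad|\beta_i|_m\le mL_1|c_i|_m .
\]
Then $c_i$ and $\beta_i$ tend to zero geometrically on each simplex of $V$. Since $c_i-c_{i+1}=d(c_iH+\beta_i)$, we get $c_0=d\sum_i(c_iH+\beta_i)$.

Combining this with \eqref{restr}, we obtain the following. If $H^d(K^*(\HH_\omega))=0$, then $(\HH_m,m)$ is good for some $m$, and so $H^d(X_n(P),\HH_m)=0$ for that $m$.

\emph{Step 3: polynomial rings.} There is an ideal $I$ of finite index such that $H^d(X_n(P),\HH)=0$ whenever $\HH^{\Gamma_I}=0$. Otherwise, choose a counterexample $\HH_m$ for the intersection of all ideals of index at most $m$. Each $\Gamma_I$ has finite index in $G$, so it has property (T) by \cite{ej}. Hence $\HH_\omega^{\Gamma_I}=0$ for every $I$. Proposition \ref{exact} now contradicts Step 2.

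As $\HH=\HH^{\Gamma_I}\oplus(\HH^{\Gamma_I})^\perp$, it remains to treat the representations of the finite group $G/\Gamma_I$. Take $\HH_m=\HH$ for all $m$. Then $\HH_\omega$ is a representation of $\St_n(P/I)$ without invariant vectors. By Lemma \ref{fan}, $K^*(\HH_\omega)$ computes $H^*(X_n(P/I),\HH_\omega)$. Corollary \ref{finite} and Step 2 complete the case $R=P$.

\emph{Step 4: general rings.} Choose a simplicial resolution $P_\bullet\to R$ by finitely generated polynomial rings over $\Z$. It exists because these rings are noetherian (cf. \cite{qu}). Each map $U_\sigma(P_\bullet)\to U_\sigma(R)$ is a weak equivalence of simplicial groups. By Lemma \ref{fan}, there is a spectral sequence
\[
E_1^{p,q}=H^q(X_n(P_p),\HH)\ \Longrightarrow\ H^{p+q}(X_n(R),\HH).
\]
The maps $P_p\to R$ are surjective, so $\HH$ has no $E_n(P_p)$-invariant vectors. Thus $E_1^{p,q}=0$ for $q\le n-2$.
\end{proof}

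\begin{proof}[Proof of Theorem \ref{main}]
Let $\HH$ be a unitary representation of $E_n(R)$ without invariant vectors. The covering $V_n^0(R)\to X_n(R)$ gives a spectral sequence
\[
E_2^{p,q}=H^p\big(E_n(R),\operatorname{Hom}(H_q(V^0_n(R),\mathbb C),\HH)\big)\ \Longrightarrow\ H^{p+q}(X_n(R),\HH).
\]
By Proposition \ref{central}, $E_2^{p,q}$ is a product of copies of $H^p(E_n(R),\HH)$ when $q\le n-3$.

Let $d\le n-2$, and assume that $H^p(E_n(R),\HH)=0$ for $p<d$. The differentials into position $(d,0)$ start at the positions $(d-q-1,q)$ with $1\le q\le d-1$. These terms are zero. So $H^d(E_n(R),\HH)$ injects into $H^d(X_n(R),\HH)$, which vanishes by Theorem \ref{volodin}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
For these rings $\SL_n=E_n$, by Suslin \cite{su1}. If a unitary representation of $\Gamma$ has no invariant vectors, then neither has the induced representation of $G$. So the first claim follows from Shapiro's lemma. For the second, apply Theorem \ref{main} to the orthogonal complement of the constants in $l^2(G/\Gamma)$.
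\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The subgroup $E_n(R)$ is normal in $G$, by \cite{su1}. Apply Theorem \ref{main} and the Hochschild--Serre spectral sequence to the orthogonal complement of $\HH^{E_n(R)}$.
\end{proof}

\begin{remark}
We expect the analogue of Theorem \ref{main} for symplectic and orthogonal groups, but we have not proved it. Lemma \ref{suslin} and the row-by-row argument of Section \ref{short} are specific to $\GL_n$.
\end{remark}

\end{document}
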